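\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{The large scale geometry of irreducible free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated free-by-cyclic group which is quasi-isometric to the mapping torus of an atoroidal and fully irreducible automorphism has atoroidal and fully irreducible monodromy. This answers, for automorphisms, a question of Mutanguha. As a consequence, local quasi-convexity of all finitely generated subgroups of infinite index is a quasi-isometry invariant amongst hyperbolic mapping tori of automorphisms of finitely generated free groups.
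\end{abstract}

\maketitle

\section{Introduction}

Fix a non-trivial free group $F$ and an automorphism $\phi$ of $F$. The \emph{free-by-cyclic group} with \emph{fibre} $F$ and \emph{monodromy} $\phi$ is the mapping torus
\[
M(\phi)=\langle F,t\mid tft^{-1}=\phi(f),\ \forall f\in F\rangle .
\]
Even when $F$ is finitely generated, few properties of $\phi$ are known to be determined by the quasi-isometry type of $M(\phi)$. By Brinkmann's theorem \cite{Br00}, $M(\phi)$ is hyperbolic exactly when $\phi$ is \emph{atoroidal}, meaning that no positive power of $\phi$ fixes a non-trivial conjugacy class. Macura \cite{Ma02} recovered the degree of growth of a polynomially growing automorphism. In the hyperbolic case, the boundary detects splittings over $\Z$ \cite{Bo98}. Its topology detects nothing more in the absence of such splittings, since it is then always the Menger curve \cite{KK00}.

The property that concerns us is the counterpart of being pseudo-Anosov. An automorphism is \emph{fully irreducible} if none of its positive powers preserves the conjugacy class of a proper non-trivial free factor. We call $M(\phi)$ \emph{irreducible} if $F$ is finitely generated and $\phi$ is atoroidal and fully irreducible. Dowdall--Kapovich--Leininger \cite{DKL15} showed that irreducibility is shared by all nearby splittings of the same group. Mutanguha \cite{Mu21} proved that it is a commensurability invariant and asked whether it is a quasi-isometry invariant. More recently, Dowdall--Guerch--Gupta--Mutanguha--Uyanik \cite{DGGMU26} proved that lamination depth is a commensurability invariant. These last two results rest on the study of subgroups, which a quasi-isometry has no reason to preserve. Our main theorem answers Mutanguha's question for automorphisms.

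\begin{theorem}\label{main}
Let $G$ be an irreducible free-by-cyclic group and let $\psi$ be an automorphism of a free group $F'$. If $M(\psi)$ is finitely generated and quasi-isometric to $G$, then $F'$ is finitely generated and $\psi$ is atoroidal and fully irreducible.
\end{theorem}

The question also makes sense for non-surjective monomorphisms. We do not treat that case, nor do we prove that lamination depth is a quasi-isometry invariant.

\subsection{Local quasi-convexity}

Linton \cite{Li25} showed that in a finitely generated mapping torus of a free group, the only obstructions to hyperbolicity and local quasi-convexity are the sub-mapping tori of finitely generated free groups. Together with Theorem \ref{main}, this gives the following.

\begin{corollary}\label{cor:lqc}
Let $G$ and $G'$ be quasi-isometric hyperbolic free-by-cyclic groups with finitely generated fibres. If every finitely generated subgroup of infinite index in $G$ is locally quasi-convex, then the same is true in $G'$.
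\end{corollary}

\subsection{From subgroups to subtrees}

Part of our argument resembles the mechanism behind Linton's theorem. He attaches to a subgroup a possibly infinite graph which is invariant under the monodromy, and bounds its relative rank by an Euler characteristic count. He then uses invariance to confine its infinite part to finitely generated periodic subgroups of the fibre. We work with a subset which is not a subgroup, namely the image of a sub-mapping torus under a quasi-isometry. The invariant graph is now cut out by the level sets of certain functions, and its rank is bounded by counting von Neumann dimensions.

Call a function on a subset of a group \emph{small} if its $\ell^2$-norm on balls grows at most polynomially. A function $u$ on the group is \emph{moderate} if its gradient is small. It is \emph{flat} on a subset $Y$ if $u-c$ is small on $Y$ for some constant $c$, called its \emph{value} on $Y$. A subtree is \emph{branching} if it has no vertices of degree less than two and its unbranched segments have bounded length.

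\begin{theorem}\label{thm:flat}
Let $G$ be an irreducible free-by-cyclic group and let $S$ be a branching subtree of the Cayley tree of its fibre. If a moderate function $u\colon G\to\R$ is flat on $gS$ for every $g\in G$, then $u$ is flat on $G$.
\end{theorem}

Counting dimensions to bound ranks of subgroups of free groups is in the spirit of work of Antol\'in--Jaikin-Zapirain \cite{AJ22,JZ24}. The use of functions with controlled gradient to study boundaries of hyperbolic groups follows Bourdon--Pajot \cite{BP03}.

\subsection{Summary of the article}

Section \ref{sec:prelim} collects background, and Section \ref{sec:flat} proves Theorem \ref{thm:flat}. The next three sections concern a reducible group $\Gamma$ and a minimal sub-mapping torus $H\leqslant\Gamma$.

In Section \ref{sec:branch} we show that the image of $H$ under a quasi-isometry to a free-by-cyclic group coarsely contains a branching subtree of a translate of the fibre.

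In Section \ref{sec:restrict} we show that an almost closed square-summable $1$-cochain on $\Gamma$ has a negligible restriction to $H$. The proof uses an inequality of the type introduced by Behrstock \cite{Be06}, and tracks in the sense of Dunwoody \cite{Du85}.

In Section \ref{sec:energy} we take a limit of cochains of least energy. The result is a moderate function on $\Gamma$ which is not flat, but which is flat on the image of $H$ under every self-quasi-isometry of $\Gamma$. In Section \ref{sec:proofs} we play this function off against Theorem \ref{thm:flat}.

\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:proofs}, all fibres are finitely generated. Chains and cochains have real coefficients, may have infinite support, and are identified with each other using the basis of cells. Thus the adjoint $d^*$ of the coboundary $d$ is the boundary map. A \emph{flow} is a $1$-chain $z$ with $d^*z=0$. We write $|\cdot|$ for the distance to the identity and $B_k$ for the ball of radius $k$. The letter $C$ denotes a constant which may change from line to line.

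\subsection{Mapping tori}

Let $G=M(\phi)$, fix a basis of $F$ of size $r$, and let $T$ be the Cayley tree. Let $X_G$ be the Cayley complex of the presentation with one relator $tst^{-1}\phi(s)^{-1}$ for each basis element $s$. Each coset of $F$ spans a copy of $T$, which we call a \emph{slice}. The group $G$ acts on $F$ by $ft^n\cdot x=f\phi^n(x)$. These maps are bi-Lipschitz, so the action extends to $\partial F$.

Sending a $2$-cell to the edge labelled by the letter $s$ in $tst^{-1}$ is a bijection from $2$-cells to edges of slices. A $2$-chain is a cycle exactly when it induces a flow on each slice and the flows on consecutive slices correspond under $\phi$. So $2$-cycles correspond bijectively to flows on $T$. Dually, there is a $G$-equivariant isomorphism
\begin{equation}\label{eq:H2}
H^2_c(X_G;\R)\cong\{\text{locally constant functions }\partial F\to\R\}/\R .
\end{equation}
It sends a $2$-cell to the indicator function of the ends on one side of its edge. In particular, every $2$-cell represents a non-zero class.

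\begin{theorem}\label{thm:known}
Let $G=M(\phi)$.
\begin{enumerate}
\item $X_G$ is contractible and all $\ell^2$-Betti numbers of $G$ vanish \cite{Lu94}.
\item If $G$ is irreducible, then every subgroup $J\rtimes\Z\leqslant G$, with $J\leqslant F$ non-trivial and finitely generated, has finite index \cite{BFH97,Mu21}.
\item If $G$ is irreducible, then $\partial G$ is the Menger curve \cite{KK00}.
\end{enumerate}
\end{theorem}

The Menger curve is connected and is not separated by two points. This has the following standard consequence, see \cite{Bo98}.

\begin{lemma}\label{lem:nocut}
Let $\Gamma$ be a hyperbolic group with Menger curve boundary and let $Q\leqslant\Gamma$ be trivial or infinite cyclic. If $\varphi\colon\Gamma\to\R$ and $d\varphi$ is supported in a bounded neighbourhood of $Q$, then $\varphi$ is constant outside some bounded neighbourhood of $Q$.
\end{lemma}

\begin{lemma}\label{lem:pair}
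Let $\psi$ be atoroidal but not fully irreducible. Then $M(\psi)$ has a finite index subgroup $\Gamma=F_1\rtimes\langle t_1\rangle$, with $F_1$ free of finite rank, such that $t_1$ normalises a proper free factor $A$ of $F_1$ and $H=A\rtimes\langle t_1\rangle$ is irreducible, quasi-convex and malnormal in $\Gamma$.
\end{lemma}

\begin{proof}
Let $A$ be a non-trivial free factor of the fibre $F'$, of least rank amongst those with periodic conjugacy class. Choose $t_1=ft^m$ normalising $A$, with $m\geqslant1$. Minimality makes $H$ irreducible. The nearest point projections to the tree of $A$ in the slices coarsely commute with the monodromy. They therefore assemble into a coarsely Lipschitz retraction onto $H$, and $H$ is quasi-convex (compare \cite{Mi98}).

Hence only finitely many double cosets $HgH\neq H$ in $F'\rtimes\langle t_1\rangle$ satisfy $H\cap gHg^{-1}\neq1$ \cite{GMRS98}. Choose representatives for them in $F'- A$. By Marshall Hall's theorem there is a characteristic subgroup $N\leqslant F'$ of finite index such that $AN$ contains none of these representatives. Take $F_1=AN$.
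\end{proof}

For such a pair we always choose a basis of $F_1$ extending a basis of $A$, so that $X_H$ is a subcomplex of $X_\Gamma$.

\subsection{Rapid decay}

Let $G$ be a non-elementary hyperbolic group. By \cite{Ha79,dlH88} there are $C,\nu\geqslant1$ such that a function $a$ supported in $B_k$ acts on $\ell^2(G)$ by convolution with norm at most $C(1+k)^\nu\|a\|_2$. The same bound holds in any \emph{tempered} orthogonal representation $\pi$, that is, one weakly contained in the regular representation. Dually,
\begin{equation}\label{eq:RD}
\Big(\sum_{g\in B_k}|\langle\pi(g)v,v'\rangle|^2\Big)^{1/2}\leqslant C(1+k)^{\nu}\|v\|\,\|v'\| .
\end{equation}
We say a cochain $\alpha$ \emph{decays} if $\sum_e b^{|e|}|\alpha(e)|^2<\infty$ for some $b>1$. The pairing of a decaying cochain with a small one converges absolutely. A decaying function on $G$ defines a bounded operator in every tempered representation, and this operator is the norm limit of its truncations.

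\subsection{Moderate and flat functions}

On a connected non-amenable graph of bounded degree, the Laplacian $\Delta=d^*d$ is invertible on square-summable functions. The operator $\Pi=1-d\Delta^{-1}d^*$ is the orthogonal projection onto the square-summable flows. Conjugating $\Delta$ by $\exp(\beta)$, where $\beta$ has small Lipschitz constant, is a small perturbation (the Combes--Thomas argument). It follows that $\Pi e$ decays for every edge $e$. It also follows that $\Delta^{-1}$ is bounded on the $\ell^2$-space with weight $(1+|x|)^{-s}$, for any $s$.

\begin{lemma}\label{lem:flux}
A moderate function $u$ on a non-elementary hyperbolic group $G$ is flat on $G$ if and only if $\langle du,\Pi e\rangle=0$ for every edge $e$. In that case $u-\Delta^{-1}d^*du$ is constant.
\end{lemma}

\begin{proof}
The function $v=\Delta^{-1}d^*du$ is small and $d(u-v)(e)=\langle du,\Pi e\rangle$. If these numbers all vanish, then $u-v$ is constant. Conversely, if $u-c$ is small, then $v=\Delta^{-1}\Delta(u-c)=u-c$.
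\end{proof}

The next lemma restates the vanishing of the first $\ell^2$-Betti number of a non-amenable group, applied to each coordinate.

\begin{lemma}\label{lem:dirichlet}
Let $G=M(\phi)$ be hyperbolic. There is a constant $C$ such that, for any function $U$ from $G$ to a Hilbert space with $\sum_e\|dU(e)\|^2<\infty$, there is a unique point $p$ with $\sum_g\|U(g)-p\|^2\leqslant C\sum_e\|dU(e)\|^2$.
\end{lemma}

A moderate function which is flat on $Y$ is flat on every bounded neighbourhood of $Y$. Moderation and flatness are preserved by composition with quasi-isometries. A quasi-isometry $f$ between mapping tori extends to a chain map $f_\#$ with bounded coefficients, which sends each cell into a bounded neighbourhood of the images of its vertices. Its adjoint $f^*$ is bounded on square-summable cochains and commutes with $d$.

\section{Functions which are flat on a branching subtree}\label{sec:flat}

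In this section we prove Theorem \ref{thm:flat}. For functions and chains on $T$, the words small, flat and decaying refer to the metric of $T$. Since balls in $T$ lie in balls of $G$ of the same radius, a small function on $G$ restricts to a small function on $T$.

\subsection{Relations between flows}

Fix an end $\xi$ of $T$. For a vertex $x$, let $T_x$ be the subtree spanned by the vertices whose ray to $\xi$ passes through $x$. A function $w\colon F\to\R$ is \emph{tame away from $\xi$} if
\[
\sum_{e\subset T_x}(1+|e|)^{-2}|dw(e)|^2<\infty\qquad\text{for all }x .
\]
It is \emph{flat on $S$ away from $\xi$, with value $c$,} if $w-c$ is small on $S\cap T_x$ for all $x$. The subsets of the trees $T_x$ are exactly the sets which do not accumulate at $\xi$, so bi-Lipschitz bijections of $F$ respect both notions.

If $S$ is branching and $x\in S$, let $\zeta_x$ be the unit current which starts at $x$ and runs to infinity in $S\cap T_x$, dividing equally at each vertex.

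\begin{lemma}\label{lem:current}
Let $w$ be tame away from $\xi$ and let $S$ be branching. Then $w$ is flat on $S$ away from $\xi$, with value $c$, if and only if
\begin{equation}\label{eq:current}
c-w(x)=\langle dw,\zeta_x\rangle\qquad\text{for all }x\in S .
\end{equation}
Moreover $|\langle dw,\zeta_x\rangle|\leqslant o(x)$, where $o\colon F\to\R$ depends on $S$ only through the bound on its unbranched segments, and $\sum_{y\in T_x}(1+|y|)^{-2}o(y)^2<\infty$ for all $x$.
\end{lemma}

\begin{proof}
Let $\mu_l$ be the probability measure recording where $\zeta_x$ arrives after $l$ steps. As $S$ is branching, $\|\mu_l\|_2\leqslant Cb^{-l}$ for some $b>1$. By the Cauchy--Schwarz inequality we may take
\[
o(x)^2=C\sum_{e\subset T_x}b^{-d(x,e)}|dw(e)|^2 .
\]
An edge lies in $T_y$ for exactly one $y$ at each given distance from it, so $o$ has the stated summability. In particular $o$ is small on each $T_x$, and \eqref{eq:current} implies flatness. Conversely, $\langle dw,\zeta_x\rangle$ is the limit of $\langle w,\mu_l\rangle-w(x)$. If $w-c$ is small on $S\cap T_x$, then $\langle w,\mu_l\rangle\to c$.
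\end{proof}

\begin{lemma}\label{lem:split}
For $1\leqslant i\leqslant m$, let $z_i$ be a decaying flow supported on a branching subtree $S_i$. Let $w$ be tame away from $\xi$, and flat away from $\xi$ on each $fS_i$, $f\in F$, with value $c_i(f)$. Suppose that $a_1,\ldots,a_m\in\ell^2(F)$ satisfy
\[
\sum_{i,f}a_i(f)\,fz_i=0 .
\]
Then for each $s\in\R$, the sum of the terms with $c_i(f)=s$ is also zero.
\end{lemma}

\begin{proof}
The chain $Z=\sum|a_i(f)|\,|fz_i|$ is square-summable by rapid decay. Let $\rho\colon\R\to[0,1]$ be Lipschitz and consider the flow
\[
\Phi=\sum_{i,f}a_i(f)\,\rho(c_i(f))\,fz_i .
\]
Let $e_y$ be the edge from a vertex $y$ towards $\xi$. If $fz_i(e_y)\neq0$, then $y\in fS_i$, and so $|c_i(f)-w(y)|\leqslant o(y)$. Subtracting $\rho(w(y))$ times the given relation, we find that $|\Phi(e_y)|\leqslant C\,o(y)Z(e_y)$.

Since $\Phi$ is a flow, for each $l\geqslant1$ the number $\Phi(e_x)$ is the sum of $\Phi(e_y)$ over the vertices $y\in T_x$ at distance $l$ from $x$. Hence
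\[
|\Phi(e_x)|\sum_{l\geqslant1}\frac1l\leqslant C\sum_{y\in T_x-\{x\}}\frac{o(y)}{d(x,y)}\,Z(e_y)<\infty .
\]
Thus $\Phi=0$. Now let $\rho$ converge pointwise to the indicator function of $\{s\}$.
\end{proof}

\subsection{The rank bound}

Let $G$ and $S$ be as in Theorem \ref{thm:flat}. For $g\in G$, let $S_g\subset T$ be the convex hull of $g\cdot\partial S$. This is a branching subtree at finite Hausdorff distance from $g\cdot S$, and $S_{fg}=fS_g$ for $f\in F$.

\begin{definition}
A pair of functions $w\colon F\to\R$ and $c\colon G\to\R$ is \emph{admissible} if there is an end $\xi$ such that $w$ is tame away from $\xi$ and, for each $g\in G$, is flat on $S_g$ away from $\xi$ with value $c(g)$.
\end{definition}

If $(w,c)$ is admissible and $g\in G$, then so is the pair $x\mapsto w(g\cdot x)$, $h\mapsto c(gh)$. Define the subgroup
\[
K=\{k\in G\mid c(gk)=c(g)\text{ for all admissible }(w,c)\text{ and all }g\in G\} .
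\]
If $gK\neq g'K$, then by invariance some admissible pair has $c(g)\neq c(g')$.

\begin{proposition}\label{prop:rank}
The subgroup $K$ has finite index in $G$.
\end{proposition}

\begin{proof}
We use the following count twice. Suppose that $z_1,\ldots,z_m$ are decaying flows on branching subtrees $S_1,\ldots,S_m$. Suppose that $g_1,\ldots,g_m\in G$ are such that, for every admissible $(w,c)$ and every $f\in F$, the function $w$ is flat on $fS_i$ away from its end, with value $c(fg_i)$. Give the flow $fz_i$ the \emph{label} $fg_iK$. Countably many admissible pairs separate all labels. Applying Lemma \ref{lem:split} to these in turn, we see that in any relation $\sum a_i(f)fz_i=0$ with $a_i\in\ell^2(F)$, the terms with a given label sum to zero. If there is no non-trivial relation with a single label, then the bounded $F$-equivariant map
\[
\ell^2(F)^m\to\ell^2(\text{edges of }T)\cong\ell^2(F)^r,\qquad(a_i)\mapsto\sum a_i(f)fz_i,
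\]
is injective. Comparing von Neumann dimensions, $m\leqslant r$.

First we show that $J=K\cap F$ is neither trivial nor cyclic. If it were, then some half-tree containing an end of $S$ would be disjoint from all its non-trivial $J$-translates. Inside it we can find $r+1$ non-zero decaying flows on $S$ with disjoint supports, each a difference of two equally dividing unit currents from a branch vertex. Take all $g_i=1$. Flows with the same label then have disjoint supports, so $r+1\leqslant r$, which is absurd.

Now let $g_1K,\ldots,g_NK$ lie in distinct $F$-orbits, and put $J_n=g_nJg_n^{-1}$. Choose a finite connected subgraph $\Theta_n\subset J_n\backslash T$ without vertices of degree one and of rank $r_n\geqslant2$. Let $S_n\subset T$ be a component of its preimage. This is a branching subtree. It lies in a bounded neighbourhood of $J_n$, and its $J_n$-translates are equal or disjoint.

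Let $(w,c)$ be admissible. The tree $S_{xg_n}$ passes within bounded distance of $x\in F$, so by Lemma \ref{lem:current} the function $x\mapsto c(xg_n)-w(x)$ is small on each $T_y$. For $x\in fJ_n$ we have $c(xg_n)=c(fg_n)$. Hence $w$ is flat on $fS_n$ away from its end, with value $c(fg_n)$.

Choose a connected spanning subgraph $\Theta_n'\subset\Theta_n$ of rank one. Lift each of the $r_n-1$ remaining edges to an edge $e$ of $S_n$ and take the decaying flow $\Pi e$, where $\Pi$ is the projection for the graph $S_n$. The translates of these flows under the stabiliser of $S_n$ in $J_n$ satisfy no square-summable relation. Indeed, such a relation gives a square-summable function $\varphi$ on $S_n$ for which $d\varphi$ is the corresponding combination of edges. Then $\varphi$ is constant on each component of the preimage of $\Theta_n'$. These components are infinite, so $\varphi=0$. As distinct $J_n$-translates of $S_n$ are disjoint, the count above gives
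\[
\sum_{n=1}^N(r_n-1)\leqslant r .
\]
It follows that $J$ has rank at most $r+1$ and that $F$ has at most $r$ orbits in $G/K$. Thus $K=J\rtimes\Z$ with $J$ non-trivial and finitely generated, and Theorem \ref{thm:known}(2) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}

We may assume that $1\in S$. Let $c(g)$ be the value of $u$ on $gS$, and let $\zeta$ be an equally dividing unit current from $1$ in $S$. As in Lemma \ref{lem:current}, $c(g)-u(g)=\langle du,g\zeta\rangle$. By rapid decay in $F$, convolution with the part of $\zeta$ at distance $l$ has exponentially small norm on $\ell^2(G)$, and it moves supports by at most $l+1$. So $c-u$ is small. Thus $c$ is moderate and flat on each $gS$ with value $c(g)$, and it suffices to show that $c$ is constant.

Suppose not. If $c$ were constant on each slice, then $c(gt)-c(g)$ would be small and constant on each slice, hence zero, and $c$ would be constant. So after translating we may assume that $w=c|_F$ is not constant. For each $n$ the function $x\mapsto c(xt^n)-c(x)$ is small, so $w$ is flat on $S_g$ with value $c(g)$ for every $g\in G$.

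We claim that there is an admissible pair $(\bar w,\bar c)$ with $\bar w=\bar c|_F$ non-constant. Let $E_j$ be the sum of $|dw(e)|^2$ over the edges of $T$ at distance $j$ from $1$. This grows at most polynomially. If it is bounded, then $(w,c)$ itself is admissible. Otherwise we pass to a rescaled limit, as follows.

Given $\epsilon>0$, choose $j$ maximising $E_j\exp(-\epsilon j)$, and note that $j\to\infty$ as $\epsilon\to0$. Let $e$ be an edge at distance $j$ from $1$. For $0\leqslant m\leqslant j$, let $x$ be the vertex between $1$ and $e$ at distance $m$ from $e$, and put
\[
Q_m(e)=\sum_{e'}(1+d(x,e'))^{-2}\exp(-\epsilon d(x,e'))\,|dw(e')|^2 ,
\]
where $e'$ runs over the edges lying beyond $x$ as seen from $1$. By the choice of $j$ we have $\sum_eQ_m(e)\leqslant2(2r)^{m+1}E_j$. Multiplying by $(4r)^{-m}$ and summing over $m$, we find an edge $e$ with $dw(e)\neq0$ and
\begin{equation}\label{eq:zoom}
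Q_m(e)\leqslant8r(4r)^m|dw(e)|^2\qquad\text{for all }m\leqslant j .
\end{equation}
Let $f$ be the endpoint of $e$ nearest to $1$. Define $c_\epsilon(g)=(c(fg)-c(f))/|dw(e)|$ and $w_\epsilon=c_\epsilon|_F$. Along a sequence $\epsilon\to0$, the points $f^{-1}$ converge to an end $\xi$, and by \eqref{eq:zoom} the functions $w_\epsilon$ converge pointwise to a non-constant function $\bar w$. By \eqref{eq:zoom} and Fatou's lemma, $\bar w$ is tame away from $\xi$. The identity \eqref{eq:current} holds for $w_\epsilon$, the tree $S_g$ and the value $c_\epsilon(g)$. Its right-hand side converges, by \eqref{eq:zoom} and the decay of $\zeta_x$. So $c_\epsilon(g)$ has a limit $\bar c(g)$, and $(\bar w,\bar c)$ is admissible by Lemma \ref{lem:current}. This proves the claim.

By Proposition \ref{prop:rank}, $\bar w$ is constant on the left cosets of a finite index subgroup of $F$. As it is not constant, $|d\bar w|$ is bounded below on a coarsely dense set of edges. This contradicts tameness. \qed

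\section{Branching subtrees in the image of a sub-mapping torus}\label{sec:branch}

In Sections \ref{sec:branch}--\ref{sec:energy}, $H=A\rtimes\Z\leqslant\Gamma$ is a pair as in Lemma \ref{lem:pair}. The aim of this section is to produce the subtree to which Theorem \ref{thm:flat} will be applied.

\begin{proposition}\label{prop:branch}
If $G=M(\phi)$ and $q\colon\Gamma\to G$ is a quasi-isometry, then a bounded neighbourhood of $q(H)$ contains a branching subtree of some slice of $G$.
\end{proposition}

\begin{lemma}\label{lem:classes}
If $V\leqslant H^2_c(X_H;\R)$ is finite dimensional, then $V\cap hV\neq0$ for only finitely many $h\in H$.
\end{lemma}

\begin{proof}
By \eqref{eq:H2}, a non-zero class determines a non-trivial finite clopen partition of $\partial A$, namely the partition into level sets. The classes in $V$ give only finitely many partitions. If the lemma fails, one of them has infinite stabiliser. So some $h\neq1$ preserves a proper non-empty clopen set, and therefore fixes a non-zero class $[\alpha]$.

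Write $h\alpha-\alpha=d\omega$, with $\alpha$ and $\omega$ finitely supported. The locally finite sum $\sum_{n\in\Z}h^n\omega$ is closed, so it equals $d\varphi$ for some $\varphi$. By Lemma \ref{lem:nocut} and Theorem \ref{thm:known}(3), we may assume that $\varphi$ is supported in a bounded neighbourhood of $\langle h\rangle$. Let $\varphi^+$ be its restriction to the half of this neighbourhood near the positive powers of $h$. Then $\sum_{n\geqslant0}h^n\omega-d\varphi^+$ is finitely supported and has coboundary $-\alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:branch}]
Let $\mathcal Z\neq0$ be the space of all $2$-cycles of $X_H$. If $\bar q$ is a quasi-inverse of $q$, then $\bar q_\#q_\#$ is boundedly chain homotopic to the identity. There are no $3$-cells, so $\bar q_\#q_\#$ fixes every $2$-cycle, and $q_\#$ is injective on $\mathcal Z$.

Regard the union of the supports of the cycles in $q_\#\mathcal Z$ as a set of edges of slices. It lies in a bounded neighbourhood of $q(H)$. Since cycles induce flows on slices, it spans a forest without vertices of degree one. Let $S$ be a component. For an edge $e$ of $S$, the coefficient of $e$ in $q_\#(\cdot)$ is a non-zero functional on $\mathcal Z$, and so defines a non-zero class $\alpha_e\in H^2_c(X_H;\R)$. We have $\alpha_e\in h_eV$, where $q(h_e)$ is at bounded distance from $e$ and $V$ is the space of classes represented in a fixed ball.

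If $e$ and $e'$ lie on an unbranched segment of $S$, then $\alpha_e=\pm\alpha_{e'}$. By Lemma \ref{lem:classes}, $d(h_e,h_{e'})$ is bounded. So $e$ and $e'$ are at bounded distance in $G$, and therefore in the slice.
\end{proof}

\section{Restricting almost closed cochains to a sub-mapping torus}\label{sec:restrict}

For a square-summable $1$-cochain $\omega$ on $X_\Gamma$, let $\Pi_H\omega$ be the orthogonal projection of $\omega|_{X_H}$ to the square-summable flows of $X_H$.

\begin{theorem}\label{thm:restrict}
Suppose that $\partial\Gamma$ is the Menger curve. For each $\delta>0$ there is a constant $C_\delta$ such that every square-summable $1$-cochain $\omega$ on $X_\Gamma$ satisfies
\[
\|\Pi_H\omega\|^2\leqslant\delta\|\omega\|^2+C_\delta\|d\omega\|^2 .
\]
\end{theorem}

\subsection{An equivariant limit}

Suppose that the theorem fails. Then there are $\delta>0$ and cochains $\omega_n$ with $\|\omega_n\|=1$, $\|d\omega_n\|\to0$ and $\|\Pi_H\omega_n\|^2\geqslant\delta$. Let $(\pi,\mathcal H)$ be an ultrapower of the regular representation of $H$. It is tempered. To an edge $e$ of $X_\Gamma$ assign the vector of $\mathcal H$ represented by the functions $h\mapsto\omega_n(h^{-1}e)$. This $\mathcal H$-valued cochain is closed and $H$-equivariant. So it equals $dU$, where $U\colon\Gamma\to\mathcal H$ is equivariant for an affine isometric action of $H$ with linear part $\pi$. By construction,
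\begin{equation}\label{eq:energy}
\sum_{e\in H\backslash X_\Gamma}\|dU(e)\|^2\leqslant1 .
\end{equation}
For an edge $e_0$ of $X_H$, the chain $\Pi_He_0$ decays, so the pairing $\langle dU,\Pi_He_0\rangle\in\mathcal H$ is defined. It is represented by the functions $h\mapsto(\Pi_H\omega_n)(h^{-1}e_0)$. Therefore
\begin{equation}\label{eq:nontrivial}
\sum_{e_0\in H\backslash X_H}\|\langle dU,\Pi_He_0\rangle\|^2\geqslant\delta .
\end{equation}

Let $j\neq H$ be a left coset of $H$. By malnormality, $j$ injects into $H\backslash\Gamma$. By \eqref{eq:energy} and Lemma \ref{lem:dirichlet}, there is a point $p(j)\in\mathcal H$ such that $U-p(j)$ is square-summable on $j$. Define $V(x)=p(xH)$ for $x\notin H$, and $V=U$ on $H$. Then $V$ is $H$-equivariant. Summing the inequality of Lemma \ref{lem:dirichlet} over double cosets shows that $U-V$ is square-summable on $H\backslash\Gamma$, and so
\begin{equation}\label{eq:energyV}
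\sum_{e\in H\backslash X_\Gamma}\|dV(e)\|^2<\infty .
\end{equation}
For a coset $i=gH$, put $U_i(x)=U(g^{-1}x)$ and $p_i(j)=p(g^{-1}j)$ for $j\neq i$. A different choice of $g$ changes both by the same isometry of $\mathcal H$.

\subsection{A Behrstock inequality}

\begin{lemma}\label{lem:path}
For each $R$ there is a $c>0$ with the following property. Let $y\in\Gamma$, and let $\gamma$ be an edge path with distinct endpoints whose Gromov product at $y$ is at most $R$. Let $a\colon\Gamma\to\R$ satisfy $|a(x)-a(y)|\geqslant1$ for each vertex $x$ of $\gamma$. Choose geodesics from $y$ to the vertices of $\gamma$. Then the sum of $|da(e)|^2$ over the edges in their union is at least $c$.
\end{lemma}

\begin{proof}
Give each edge $e$ the length $\exp(-\epsilon d(y,e))$. For a small fixed $\epsilon$, the resulting path metric $\varrho$ is comparable, on pairs of distinct vertices, to $\exp(-\epsilon(x|x')_y)$ \cite[Chapter 4]{BHK01}. So the $\varrho$-diameter of $\gamma$ is bounded below in terms of $R$.

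The geodesic from $y$ to a vertex $x$ of $\gamma$ contains an edge $e$ with $|da(e)|\geqslant C^{-1}\exp(-\epsilon d(y,e)/2)$. The edges at $x$ then lie within $\varrho$-distance $C|da(e)|^2$ of $e$. These neighbourhoods cover the connected set $\gamma$, so the sum of their diameters is at least the diameter of $\gamma$.
\end{proof}

\begin{lemma}\label{lem:behrstock}
If $i,j,k$ are distinct cosets of $H$, then $p_i(k)=p_i(j)$ or $p_j(k)=p_j(i)$.
\end{lemma}

\begin{proof}
Suppose that both differences have norm greater than $2\eta>0$. Put
\[
a_i=\|U_i-p_i(j)\|,\qquad a_j=\|U_j-p_j(i)\|,\qquad w_0=\big(\min\{a_i,a_j,2\eta\}-\eta\big)_+ .
\]
Then $w_0=\eta$ at all but finitely many points of $k$. Also $a_j$ tends to zero along $i$, so $w_0=0$ at all but finitely many points of $i$. As $H$ is one-ended, one component $\Omega$ of the subgraph spanned by $\{w_0>0\}$ contains all but finitely many points of $k$. Let $w$ equal $w_0$ on $\Omega$ and zero elsewhere. Then $dw$ is supported on edges meeting $\Omega$, and $|dw|\leqslant\|dU_i\|+\|dU_j\|$. We show that $dw$ is square-summable. Since $w$ has different limits along $k$ and $i$, this will contradict Lemma \ref{lem:dirichlet}.

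Let $\pr_i$ and $\pr_j$ be nearest point projections to $i$ and $j$. A set with bounded image under $\pr_j$ meets each orbit of the stabiliser of $j$ in boundedly many points. By \eqref{eq:energy}, $dU_j$ is square-summable on the edges meeting such a set. By symmetry, it therefore suffices to show that $\pr_i(\Omega)$ is bounded.

Suppose that $y_n\in\pr_i(\Omega)$ tend to infinity, and fix a large constant $R$. Since $\Omega$ is connected, it contains a path $\gamma_n$ which starts at a point projecting to $y_n$ and stops when its projection first reaches distance at least $R$ from $y_n$. By quasi-convexity, the endpoints of $\gamma_n$ have bounded Gromov product at $y_n$. Also, the union $N_n$ of geodesics from $y_n$ to the vertices of $\gamma_n$ projects to a bounded neighbourhood of $y_n$. We have $a_j>\eta$ on $\gamma_n$ and $a_j(y_n)\to0$. By Lemma \ref{lem:path}, the sum of $\|dU_j\|^2$ over $N_n$ is bounded below for large $n$.

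On the other hand, $\pr_i(j)$ is bounded because $H$ is quasi-convex and malnormal. So by hyperbolicity, all points whose projection to $i$ is far from $\pr_i(j)$ project to a single bounded subset of $j$. Thus $dU_j$ is square-summable on the union of the $N_n$ for large $n$. Since the $N_n$ leave every finite set, this is a contradiction.
\end{proof}

Call a $2$-cell of $X_\Gamma$ \emph{singular} if it has a vertex in $H$, or if $V$ takes at least three values on its vertices.

\begin{lemma}\label{lem:singular}
There are only finitely many $H$-orbits of singular $2$-cells.
\end{lemma}

\begin{proof}
Given cosets $k_1,k_2,k_3$, there is at most one other coset $i$ for which the three points $p_i(k_l)$ are distinct. Indeed, let $i$ be one and let $j$ be a further coset. At least two of the $k_l$ have $p_i(k_l)\neq p_i(j)$, and both of these satisfy $p_j(k_l)=p_j(i)$ by Lemma \ref{lem:behrstock}. Hence, for a fixed $2$-cell $\sigma$, only finitely many cosets $gH$ make $g^{-1}\sigma$ singular. There are finitely many $\Gamma$-orbits of $2$-cells, so the lemma follows.
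\end{proof}

\subsection{Tracks}

Fix a coset $j\neq H$. Let $\theta=p(j)$, and let $W\leqslant H$ be the stabiliser of $\theta$ under the affine action.

\begin{lemma}\label{lem:W}
The group $W$ is neither trivial nor cyclic.
\end{lemma}

\begin{proof}
The set $\Omega=\{x\notin H\mid V(x)=\theta\}$ is a non-empty $W$-invariant union of cosets of $H$. Let $E$ be the set of edges leaving $\Omega$, oriented outwards. Two edges of $E$ in the same $H$-orbit are in the same $W$-orbit.

Let \emph{parallelism} be the equivalence relation on $E$ generated by lying on a common non-singular $2$-cell. On such a cell, $\|dV\|$ takes a single positive value on the edges of $E$. By \eqref{eq:energyV}, each parallelism class meets only finitely many $W$-orbits.

Now let $\tau$ be a class of the coarser relation on $E$ generated by lying on any common $2$-cell. Either $\tau$ is a single parallelism class, or each parallelism class in $\tau$ contains an edge of a singular cell. In the second case, these parallelism classes fall into finitely many $W$-orbits by Lemma \ref{lem:singular}. In both cases $\tau$ lies in a bounded neighbourhood of $W$.

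The restriction of $d1_\Omega$ to $\tau$ is closed, so it equals $d\varphi$ for some $\varphi$. Let $x,x'$ be the endpoints of an edge of $\tau$. No edge of $E$ joins two points of the same coset. So $\varphi$ is constant on each of $xH$ and $x'H$, with different values. Neither coset lies in a bounded neighbourhood of a cyclic subgroup. By Lemma \ref{lem:nocut}, $W$ cannot be trivial or cyclic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:restrict}}

Since $H$ is torsion-free and hyperbolic, $W$ contains a non-abelian free group. So $W\cap A$ contains a free subgroup $J$ of rank two. Its minimal subtree $S$ in the Cayley tree of $A$ is branching and lies in a bounded neighbourhood of $J$.

For $v\in\mathcal H$, define $u\colon H\to\R$ by $u(h)=\langle h\theta,v\rangle$. By \eqref{eq:RD}, $u$ is moderate and differs from $\langle U,v\rangle|_H$ by a small function. It is constant on each coset $hJ$, and so is flat on each $hS$. As $H$ is irreducible, Theorem \ref{thm:flat} shows that $u$ is flat on $H$. By Lemma \ref{lem:flux}, $\langle dU,\Pi_He_0\rangle$ is orthogonal to $v$ for every edge $e_0$ of $X_H$. Since $v$ was arbitrary, this contradicts \eqref{eq:nontrivial}. \qed

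\section{Cochains of least energy}\label{sec:energy}

In this section we construct the function which distinguishes $\Gamma$ from an irreducible group.

\begin{theorem}\label{thm:function}
Suppose that $\partial\Gamma$ is the Menger curve. There is a moderate function $u\colon\Gamma\to\R$ which is not flat on $\Gamma$, but is such that $u\circ f$ is flat on $H$ for every quasi-isometry $f\colon\Gamma\to\Gamma$.
\end{theorem}

\subsection{A spectral function}

Let $D$ be the restriction of $d$ to the Hilbert space of square-summable flows on $X_\Gamma$. By Theorem \ref{thm:known}(1), $D$ is injective and has dense image in the square-summable $2$-cochains. For $\lambda>0$ put
\[
R_\lambda=\lambda^2(\lambda^2+D^*D)^{-1},\qquad\kappa(\lambda)=\tr R_\lambda=\sum_{e\in\Gamma\backslash X_\Gamma}\langle R_\lambda\Pi e,\Pi e\rangle ,
\]
where $\tr$ is the von Neumann trace. The Cauchy--Schwarz inequality gives, for every edge $e$ and square-summable $1$-cochain $\omega$,
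\begin{equation}\label{eq:variational}
|\langle\omega,\Pi e\rangle|^2\leqslant\kappa(\lambda)\big(\|\Pi\omega\|^2+\lambda^{-2}\|d\omega\|^2\big).
\end{equation}
Define $\kappa_H$ in the same way for $X_H$. It satisfies the analogous inequality.

\begin{lemma}\label{lem:monotone}
We have $\kappa_H\leqslant\kappa$.
\end{lemma}

\begin{proof}
By the polar decomposition of $D$, we have $\kappa(\lambda)=\tr\lambda^2(\lambda^2+DD^*)^{-1}$. Thus
\[
\kappa(\lambda)=\sum_{\sigma\in\Gamma\backslash X_\Gamma}\ \sup_{\mu\neq0}\frac{|\mu(\sigma)|^2}{\|\mu\|^2+\lambda^{-2}\|d^*\mu\|^2},
\]
where $\sigma$ runs over orbits of $2$-cells and $\mu$ over square-summable $2$-chains. The same formula for $\kappa_H$ has fewer terms, and each supremum is over a smaller space.
\end{proof}

The next lemma is a quantitative form of the statement that zero lies in the spectrum, compare \cite{Lo96}.

\begin{lemma}\label{lem:lower}
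There is an $\epsilon>0$ such that $\kappa(\lambda)\geqslant\lambda^{2-\epsilon}$ for arbitrarily small $\lambda$.
\end{lemma}

\begin{proof}
Let $\epsilon=1/(4\nu)$, with $\nu$ as in \eqref{eq:RD}, and suppose that $\kappa(\lambda)<\lambda^{2-\epsilon}$ for all small $\lambda$. Let $P_0$ be the spectral projection of $(DD^*)^{1/2}$ for $(1/2,\infty)$. For $n\geqslant1$, let $P_n$ be the one for $(2^{-n-1},2^{-n}]$. Then $\sum P_n=1$ and $\tr P_n\leqslant C2^{-n(2-\epsilon)}$.

Fix a $2$-cell $\sigma$ and put $\beta_n=D^{-1}P_n\sigma$. We have $\|\beta_n\|\leqslant C2^{n\epsilon/2}$. We also have $\beta_n(ge)=\langle P_n\sigma,g(D^{-1}P_n)^*e\rangle$, where the norms of the two vectors have product at most $2^{n+1}\tr P_n\leqslant C2^{-n/2}$. By \eqref{eq:RD}, the $\ell^2$-norm of $\beta_n$ on $B_k$ is at most $Ck^\nu2^{-n/2}$. Use the first bound when $2^n\leqslant k^{2\nu}$ and the second otherwise. We find that $\beta=\sum\beta_n$ converges pointwise and satisfies
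\[
d\beta=\sigma,\qquad\sum_{e\subset B_k}|\beta(e)|^2\leqslant Ck^{1/2}.
\]
As $d\beta$ is integral, there is a function $u$ from $\Gamma$ to the unit circle in $\mathbb C$ which is multiplied by $\exp(2\pi i\beta(e))$ along each edge $e$. It satisfies $|du|\leqslant2\pi|\beta|$.

Multiply $du$ by a $(1/k)$-Lipschitz cut-off function equal to $1$ on $B_k$ and to $0$ outside $B_{2k}$. The result is a cochain $\omega$ with $\|\omega\|^2+k^2\|d\omega\|^2\leqslant Ck^{1/2}$. Applying \eqref{eq:variational} with $\lambda=1/k$ and letting $k\to\infty$, we see that $\langle du,\Pi e\rangle=0$ for all $e$. By Lemma \ref{lem:flux}, $u-c=\Delta^{-1}d^*du$ for some $c\in\mathbb C$.

Now $\beta$ is square-summable for the weight $(1+|\cdot|)^{-3/4}$, and hence so is $u-c$. Since $\sum l^{-3/4}$ diverges, there are spherical shells about $1$, arbitrarily wide and far away, on which $|u-c|$ and $|\beta|$ are less than $1/100$. On such a shell, $\beta=d\varphi$ with $\varphi=\frac1{2\pi}\arg(u/c)$. Extend $\varphi$ by zero. The part of $\beta-d\varphi$ lying inside the shell is then a finitely supported cochain with coboundary $\sigma$. This contradicts \eqref{eq:H2}.
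\end{proof}

\subsection{Proof of Theorem \ref{thm:function}}

The function $\kappa(\lambda)\lambda^{\epsilon/2-2}$ is continuous and tends to zero at infinity. By Lemma \ref{lem:lower} it is unbounded near zero. Choosing points at which it is at least as large as at all larger arguments, we obtain $\lambda_n\to0$ with
\begin{equation}\label{eq:scales}
\lambda_n^2/\kappa(\lambda_n)\to0,\qquad\kappa(L\lambda_n)\leqslant L^{2-\epsilon/2}\kappa(\lambda_n)\quad\text{for all }L\geqslant1 .
\end{equation}
After passing to a subsequence, there is an edge $e_0$ for which $k_n=\langle R_{\lambda_n}\Pi e_0,\Pi e_0\rangle$ is at least $\kappa(\lambda_n)/C$. Put $\omega_n=R_{\lambda_n}\Pi e_0/k_n$. This is a flow with $\omega_n(e_0)=1$ and
\begin{equation}\label{eq:least}
\|\omega_n\|^2+\lambda_n^{-2}\|d\omega_n\|^2=1/k_n\leqslant C/\kappa(\lambda_n).
\end{equation}
We have $\omega_n(ge)=\langle R_{\lambda_n}^{1/2}\Pi e_0,gR_{\lambda_n}^{1/2}\Pi e\rangle/k_n$. So by \eqref{eq:RD}, the $\ell^2$-norm of $\omega_n$ on $B_k$ is at most $C(1+k)^\nu$, uniformly in $n$. Passing to a further subsequence, the $\omega_n$ converge pointwise to a small cochain, and their pairings with any decaying chain converge too. By \eqref{eq:scales} and \eqref{eq:least} the limit is closed, so it equals $du$ for a moderate function $u$. Since $\langle du,\Pi e_0\rangle=\lim\omega_n(e_0)=1$, the function $u$ is not flat on $\Gamma$.

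Let $f\colon\Gamma\to\Gamma$ be a quasi-isometry. The cochains $f^*\omega_n$ satisfy the bound in \eqref{eq:least} with a constant $C_f$ in place of $C$. They converge pointwise to $d(u\circ f)$, again with a uniform polynomial bound. Let $e$ be an edge of $X_H$, and let $\delta>0$ and $L\geqslant1$. We apply \eqref{eq:variational} in $X_H$ with parameter $L\lambda_n$, followed by Lemma \ref{lem:monotone}, Theorem \ref{thm:restrict} and \eqref{eq:scales}:
\begin{align*}
|\langle f^*\omega_n,\Pi_He\rangle|^2
&\leqslant\kappa(L\lambda_n)\Big(\delta\|f^*\omega_n\|^2+\big(C_\delta+(L\lambda_n)^{-2}\big)\|df^*\omega_n\|^2\Big)\\
&\leqslant C_fL^{2-\epsilon/2}\big(\delta+C_\delta\lambda_n^2+L^{-2}\big).
\end{align*}
Let $n\to\infty$, then $\delta\to0$, and then $L\to\infty$. We obtain $\langle d(u\circ f),\Pi_He\rangle=0$. By Lemma \ref{lem:flux}, $u\circ f$ is flat on $H$. \qed

\section{Quasi-isometries of irreducible groups}\label{sec:proofs}

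\subsection{Proof of Theorem \ref{main}}

The group $M(\psi)$ is hyperbolic, with Menger curve boundary. By work of Feighn--Handel \cite{FH99}, in the form given in \cite[Section 4.3]{Li25}, it has a finite two-dimensional classifying space and $\chi(M(\psi))\leqslant0$, with equality only if $F'$ is finitely generated. The conclusion of Lemma \ref{lem:dirichlet} is invariant under quasi-isometry, so the first $\ell^2$-Betti number of $M(\psi)$ vanishes. Its Euler characteristic therefore equals its second $\ell^2$-Betti number, which is non-negative. Hence $F'$ is finitely generated. As $M(\psi)$ is hyperbolic, $\psi$ is atoroidal.

Suppose that $\psi$ is not fully irreducible. Let $H\leqslant\Gamma$ be given by Lemma \ref{lem:pair}, and let $q\colon\Gamma\to G$ be a quasi-isometry with quasi-inverse $\bar q$. Let $u$ be the function from Theorem \ref{thm:function}. Then $u\circ\bar q$ is moderate and is not flat on $G$.

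For $g\in G$, the map $x\mapsto\bar q(g\,q(x))$ is a quasi-isometry of $\Gamma$. So $u\circ\bar q$ is flat on $g\,q(H)$ for every $g\in G$. By Proposition \ref{prop:branch}, there is a branching subtree $S\subset T$ with a translate contained in a bounded neighbourhood of $q(H)$. Thus $u\circ\bar q$ is flat on every translate of $S$. This contradicts Theorem \ref{thm:flat}. \qed

\subsection{Proof of Corollary \ref{cor:lqc}}

If $G$ were not irreducible, then the subgroup $H=A\rtimes\Z$ from Lemma \ref{lem:pair} would be finitely generated and of infinite index. It is not locally quasi-convex, since $A$ is an infinite normal subgroup of infinite index in $H$. So $G$ is irreducible, and by Theorem \ref{main} so is $G'$. Every finitely generated subgroup of infinite index in an irreducible group is locally quasi-convex, by \cite[Corollary 1.2]{Li25} and the discussion following it. \qed

\end{document}
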